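# Hölder stability in the inverse problem for the wave equation: trapped rays and partial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a potential in the wave equation from measurements on an open subset of a closed Riemannian manifold, or on an open part of a strictly convex boundary. We give a condition on pairs of rays that implies Hölder stability and allows caustics, reflections and open sets of trapped rays. For generic metrics, it is also necessary for stability with an exponent above 1/2. In particular, an arbitrarily small measurement set gives Hölder stability on every flat torus and on generic closed manifolds of negative curvature. The proof adapts the packet-beam matching of Berra, de Hoop and Romero to products of two Gaussian beams.

## 1. Introduction

### 1.1. The inverse problem

Waves on a compact Riemannian manifold $(M,g)$ are scattered by a potential $q$ according to the equation
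$$P_qu:=\partial_t^2u-\Delta_gu+q(x)u=0 .$$
Suppose that waves are generated and recorded during a time $T$ on a set $\mathcal O$, which is open in $\partial M$ or, when $M$ is closed, in $M$. The measurements define a bilinear form $\Lambda_q$. By the boundary control method, $\Lambda_q$ determines $q$ for every $\mathcal O$, provided that $T$ is large. That method rests on unique continuation, and the resulting moduli of continuity are logarithmic or weaker. Hölder estimates are usually derived from the geodesic X-ray transform, and they inherit its restrictions on caustics and trapping.

This leaves open the question of which configurations $(M,g,\mathcal O,T)$ give Hölder stability. For the control problem, the corresponding question is answered by the condition of Bardos, Lebeau and Rauch [4]: every ray must reach $\mathcal O$. In this article we give a geometric condition for the inverse problem and show that it is sharp for generic metrics. It is much weaker than the control condition.

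We start from the method of Berra, de Hoop and Romero [8]. They match a Gaussian beam to each element of a frame of wavepackets, propagate the beams backwards, and control their sum through caustics by Bessel bounds for well-spread families. We match each frame element to a *pair* of beams. The program has four parts.

*(i) Packet-beam matching.* Given a wavepacket centered at $(x,\xi)$, we choose two beams that cross at $x$, with directions related by the reflection in $\xi^\perp$. Their profiles are designed so that their product, integrated in time, is the given packet to leading order.

*(ii) Back-propagation.* One beam is traced backwards to $\mathcal O$, where it defines a source. The other is traced forwards to $\mathcal O$, where it defines a receiver. To first order, the measurement is a frame coefficient of the potential.

*(iii) Multiple scattering.* The pairs of beams form a well-spread family on $M\times M$. The Bessel bound for this family shows that all the nonlinear terms together are smoother than the linear one.

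*(iv) From uniqueness to stability.* By (ii) and (iii), the data depend analytically on the potential, and the derivative has closed range and finite-dimensional kernel. The Łojasiewicz inequality then turns the qualitative uniqueness theorem into a Hölder estimate.

### 1.2. Assumptions and results

We assume that $n=\dim M\ge2$ and that $\partial M$ is empty or strictly convex. The metric is known, and the potential is unknown on a compact set $K$ in the interior. If $M$ is closed, one can take $K=M$.

A covector $(x,\xi)$ is *visible* if some ray that starts on $\mathcal O$, and is deflected at $x$ by a mirror with normal $\xi$, returns to $\mathcal O$ within a total time less than $T$. It is *simply visible* if the incident and deflected rays can be chosen with no second simultaneous meeting in $K$ (Definition 3.2).

Suppose that all covectors over $K$ are simply visible and that $T>2\operatorname{diam}M$. We prove that, for every smooth $q_0$,
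$$\|q-q_0\|_{H^s}\le C\,\|\Lambda_q-\Lambda_{q_0}\|^{\mu},\qquad \mu>0, \tag{1.1}$$
for all $q$ in a bounded subset of $H^k$, where $k>s>n/2$. The data may be measured in an arbitrarily weak Sobolev norm. Near an open and dense set of potentials, both $q$ and $q_0$ may vary, and $\mu\to1$ as $k\to\infty$ (Theorem 6.1).

Conversely, a single invisible covector rules out (1.1) with $\mu>1/2$, for every $q_0$ and every $k$ (Theorem 7.1). For a residual set of metrics, visibility and simple visibility coincide (Theorem 8.1). For these metrics, visibility is thus necessary and sufficient for stability with exponents close to one near generic potentials, up to an arbitrarily small enlargement of $\mathcal O$ and $T$ (Corollary 8.2).

Visibility holds for large $T$ if, at each point of $K$, *more than half* of the directions lead to $\mathcal O$. Nothing is required of the other rays. We also obtain (1.1) for every nonempty open $\mathcal O$ on all flat tori, and on generic closed manifolds of negative curvature (Corollary 8.3).

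We do not decide whether exponents $\mu\le1/2$ can survive in the invisible case. For exceptional metrics, we also leave open the case of covectors that are visible but not simply visible.

### 1.3. Related work

Uniqueness is due to Belishev and Kurylev [5], combined with Tataru's theorem [29]; see [15, 17] for partial data. Logarithmic or iterated logarithmic estimates for general geometries or small measurement sets are proved in [6, 10, 13]. General mechanisms of instability are studied in [16].

Hölder stability is known for simple manifolds with data on the whole boundary, by work of Stefanov and Uhlmann [25], Bellassoued and Dos Santos Ferreira [7], and Montalto [21]. Isakov and Sun [14] treated boundary subsets of Euclidean domains. For the wave speed, Bao and Zhang [3] allowed fold caustics under a regularity condition, and Stefanov, Uhlmann and Vasy [27] allowed conjugate points and partial data under a convex foliation condition. Liu and Oksanen [18] obtained Lipschitz estimates for bounded frequency components under an observability assumption.

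The closest result on trapping is that of Arnaiz and Guillarmou [1]. They use the whole boundary, and assume a hyperbolic trapped set and the absence of conjugate points. They also suggest that Hölder stability should fail in general. We are not aware of earlier Hölder estimates for arbitrarily small measurement sets, or of a geometric characterization of the stable cases.

Several of our ingredients are known in other settings.

- In linearized seismic imaging, pairs of rays that meet only once are known to give microlocal ellipticity; see Beylkin [9], Rakesh [22] and Stolk [28]. Section 4 is a wavepacket form of this principle.
- Analytic Fredholm structures appear in Euclidean backscattering [12, 20].
- The finite-dimensional reduction behind Lemma 6.3 is the one used by Simon [24], and the final interpolation follows the pattern of [26].
- Well-spread families and their Bessel bounds come from [8], which builds on Bao, Qian, Ying and Zhang [2]. The frame goes back to Córdoba and Fefferman [11]; see [30] for manifolds.

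### 1.4. Organization

Section 2 collects the facts on wavepackets and beams. Section 3 defines the data and the visibility conditions. The matching is carried out in Section 4, and multiple scattering is estimated in Section 5. The stability theorem is proved in Section 6 and its converse in Section 7. Section 8 contains the geometric arguments. Appendix A proves the two lemmas on wavepackets.

### 1.5. Notation

The manifold $M$ is smooth, compact and connected, with interior $M^\circ$. We identify vectors and covectors, and write $\langle f,h\rangle=\int fh\,dV_g$, without conjugation. For $x\in M^\circ$ and $v\in S_xM$, the *ray* $\gamma_v$ is the geodesic with initial velocity $v$, continued by reflection. By strict convexity, its reflections are transversal and do not accumulate. We set
$$R_\xi v=v-2|\xi|^{-2}(v\cdot\xi)\,\xi .$$

The set $K\subset M^\circ$ is the closure of an open set with smooth, possibly empty, boundary. The space $H^s_K$ consists of the $H^s$ functions supported in $K$. A family depending on a large parameter $\lambda$ is *negligible* if it is $O(\lambda^{-J})$ in $C^J$ for every $J$.

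## 2. Gaussian wavepackets and Gaussian beams

### 2.1. Wave molecules and Bessel bounds

Let $(\Sigma,\nu)$ be a measure space and $\sigma\mapsto(x_\sigma,\xi_\sigma)\in T^*M$ a measurable map. We assume that $x_\sigma$ stays in a compact subset of $M^\circ$ and that $\lambda=|\xi_\sigma|\ge1$.

**Definition 2.1.** Functions $m_\sigma$ are *molecules* with centers $(x_\sigma,\xi_\sigma)$ if, up to negligible terms, they are supported in a fixed small ball around $x_\sigma$ and have the form
$$m_\sigma(y)=\lambda^{n/4}e^{i\xi_\sigma\cdot y}a_\sigma(\lambda^{1/2}y)$$
in normal coordinates at $x_\sigma$, with $a_\sigma$ in a bounded subset of the Schwartz space.

The *cell* at $(x,\xi)$ consists of the $(x',\xi')$ with $d(x,x')\le|\xi|^{-1/2}$ and $|\xi-\xi'|\le|\xi|^{1/2}$, where covectors are compared by parallel transport. The family is *well-spread* if the set of $\sigma$ with center in a given cell has uniformly bounded measure.

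**Lemma 2.2** (Bessel bounds). *Let $\{m_\sigma\}$ be a well-spread family of molecules and $r\in\mathbb R$. For $f$ supported in a fixed compact subset of $M^\circ$,*
$$\int\lambda^{2r}|\langle f,m_\sigma\rangle|^2d\nu\lesssim\|f\|_{H^r}^2,\qquad \Big\|\int c_\sigma m_\sigma\,d\nu\Big\|_{H^r}^2\lesssim\int\lambda^{2r}|c_\sigma|^2d\nu .$$

This is a continuous version of the bounds in [8, Appendix B]. It is local, and we also use it on $M^\circ\times M^\circ$.

### 2.2. A frame

For $z=(x,\xi)$ we set, in normal coordinates at $x$,
$$\psi_z(y)=|\xi|^{n/4}e^{i\xi\cdot y-|\xi||y|^2/2},$$
multiplied by a fixed cut-off equal to one near $y=0$.

**Lemma 2.3.** *Let $K'\subset M^\circ$ be a compact neighborhood of $K$, and let $\lambda_0\ge1$ and $r\in\mathbb R$. For $p\in H^{r-1/2}_K$,*
$$\|p\|_{H^r}^2\lesssim\int_{x\in K',\,|\xi|\ge\lambda_0}|\xi|^{2r}|\langle p,\psi_z\rangle|^2\,dz+\|p\|^2_{H^{r-1/2}} .$$
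*In particular, $p\in H^r$ if the right-hand side is finite.*

### 2.3. Gaussian beams

We use the classical construction of beams of infinite order, with transversal reflections [23, 15]. Fix a smooth real potential $q_*$ and a bounded time interval. Let $x\in M^\circ$, $\omega\in S_xM$, $\kappa\in\mathbb R\setminus\{0\}$, and let $B$ be a positive definite quadratic form on $T_xM$. For large $\lambda$, there is a function $\Phi$, supported in an arbitrarily thin tube around $\{(t,\gamma_\omega(t))\}$, with the following properties.

(G1) $P_{q_*}\Phi$ and $\Phi|_{\partial M}$ are negligible.

(G2) If $\vartheta\in C_c^\infty(M^\circ)$, then $\vartheta\Phi(t,\cdot)$ vanishes or is a molecule with center $(\gamma_\omega(t),\lambda\kappa\dot\gamma_\omega(t))$.

(G3) For small $t$, in normal coordinates at $x$, we have $\Phi=\lambda^{n/4}Ae^{i\lambda\theta}$, where $A=1+O(|t|+|y|+\lambda^{-1})$ and
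$$\theta(t,y)=\kappa(\omega\cdot y-t)+\tfrac i2B(y-t\omega)+O(|(t,y)|^3).$$

The expansion in (G3) follows from the eikonal equation, because $g$ is Euclidean to first order in normal coordinates. The beams depend smoothly on $(x,\omega,\kappa,B)$, and all estimates are uniform on compact sets of parameters.

## 3. The inverse problem

### 3.1. Setting and assumptions

Let $\mathcal Q$ be the set of smooth real potentials $q$ such that $q-q_*$ is supported in $K$. For $f,f'\in C_c^\infty((0,T)\times\mathcal O)$, we define a solution $u^f_q$, vanishing for $t<0$, and the data as follows.

- *Boundary measurements* ($\mathcal O\subset\partial M$). Here $P_qu_q^f=0$, $u^f_q|_{\partial M}=f$, and $\Lambda_q(f,f')=\int f'\,\partial_\nu u_q^f$.
- *Interior measurements* ($\partial M=\emptyset$, $\mathcal O\subset M$). Here $P_qu_q^f=f$, and $\Lambda_q(f,f')=-\int f'u^f_q$.

Let $w_q^{f'}$ solve the same problem with datum $f'$ and vanish for $t>T$. In both cases, $\|u^f_q\|_{L^2((0,T)\times M)}\lesssim\|f\|_{L^2}$; see [19]. Integration by parts gives
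$$(\Lambda_{q_1}-\Lambda_{q_2})(f,f')=\int_0^T\langle(q_1-q_2)u_{q_1}^f,w_{q_2}^{f'}\rangle\,dt. \tag{3.1}$$
For an integer $m\ge0$, we let $\|\Lambda_{q_1}-\Lambda_{q_2}\|_m$ be the supremum of the modulus of (3.1) over $\|f\|_{H^m},\|f'\|_{H^m}\le1$.

We also consider $q=q_*+p$ with complex $p\in H^s_K$, $s>n/2$. Let $\mathcal H^r$ be the Sobolev scale of the Laplacian, with the Dirichlet condition if $\partial M\neq\emptyset$. Let $W_p(t)$ map $h$ to the solution of $P_qu=0$ with Cauchy data $(0,h)$ and the same boundary condition.

Multiplication by $p$ is bounded on $\mathcal H^r$ for $|r|\le s$. The Volterra series therefore shows that
$$W_p(t):\mathcal H^{r-1}\to\mathcal H^r,\qquad 0\le r\le s,\quad |t|\le T, \tag{3.2}$$
is holomorphic in $p$, and bounded for $p$ in bounded sets. It is equal to its transpose. With $E_pU(t)=\int_{t'<t}W_p(t-t')U(t')\,dt'$, we have
$$u^f_{q_*+p}=u^f_{q_*}-E_p(p\,u_{q_*}^f). \tag{3.3}$$

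### 3.2. Uniqueness

**Theorem 3.1** ([5, 29]; see [15, 17]). *If $T>2\operatorname{diam}M$, $q_1,q_2\in\mathcal Q$ and $\Lambda_{q_1}=\Lambda_{q_2}$, then $q_1=q_2$.*

The references treat boundary measurements on any open $\mathcal O$, with $T>2\max_xd(x,\mathcal O)$. They determine $q$ up to an isometry that fixes $\mathcal O$ pointwise, and such an isometry is the identity.

The interior case reduces to this one. Equal data give $q_1=q_2$ on $\mathcal O$. Remove a small ball $B\Subset\mathcal O$. A smooth wave in $M\setminus B$ extends smoothly into $B$, and is therefore generated by a source supported in $\overline B$. Hence the Dirichlet-to-Neumann maps of $M\setminus B$ agree.

### 3.3. The visibility conditions

**Definition 3.2.** Let $x\in M^\circ$ and $\xi\in T_x^*M\setminus\{0\}$.

(a) The covector $(x,\xi)$ is *visible* if there are $v\in S_xM$ and $a\le0\le b$ such that
$$\gamma_v(a)\in\mathcal O,\qquad\gamma_{R_\xi v}(b)\in\mathcal O,\qquad b-a<T. \tag{3.4}$$

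(b) It is *simply visible* if (3.4) can be satisfied with $v\cdot\xi\neq0$ and $a<0<b$, in such a way that there is no $t\in[a,b]\setminus\{0\}$ with $\gamma_v(t)=\gamma_{R_\xi v}(t)\in K$.

(c) It is *invisible* if (3.4) cannot be satisfied even with $\overline{\mathcal O}$ in place of $\mathcal O$ and $b-a\le T$.

Conditions (a) and (b) are open in $(x,\xi,v)$. For (b), meetings near $t=0$ are excluded because $v\ne R_\xi v$, and the remaining times form a compact set. The set of invisible covectors is also open.

## 4. Packet-beam matching

In Sections 4–6 we assume that every covector over $K$ is simply visible.

### 4.1. The family of pairs

We cover the unit covectors over a compact neighborhood $K'$ of $K$ by finitely many small closed balls $U_i$. For $(x,\xi/|\xi|)\in U_i$, we take a small closed ball $V_i(x)\subset S_xM$ of directions satisfying Definition 3.2(b), with a fixed radius and a center depending smoothly on $x$. Let $\Sigma$ be the disjoint union of the sets
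$$\Sigma_i=\{\sigma=(x,\xi,v):\ (x,\xi/|\xi|)\in U_i,\ v\in V_i(x),\ |\xi|\ge\lambda_0\},$$
where $\lambda_0$ is large. We use the measure $d\sigma=dx\,d\xi\,dv$ and the spaces
$$\mathcal Y^r=L^2(\Sigma,\lambda^{2r}d\sigma),\qquad\lambda=|\xi| .$$

For $\sigma\in\Sigma$, set $\omega_1=v$, $\omega_2=R_\xi v$ and $\kappa=\lambda/(2v\cdot\xi)$. Then $|\kappa|\asymp1$ and
$$\lambda\kappa(\omega_1-\omega_2)=\xi. \tag{4.1}$$

### 4.2. Matching the profiles

**Lemma 4.1.** *For unit vectors $\omega_1\ne\omega_2$, there are a vector $\ell$ and positive definite quadratic forms $B_1,B_2$, depending smoothly on $(\omega_1,\omega_2)$, such that*
$$B_1(y-t\omega_1)+B_2(y-t\omega_2)=|y|^2+(t-\ell\cdot y)^2=:Q(t,y).$$

*Proof.* Let $c=\omega_1\cdot\omega_2<1$ and $\ell=(\omega_2-c\,\omega_1)/(1-c)$. Then $\ell\cdot\omega_1=0$ and $\ell\cdot\omega_2=1+c$. Hence the vectors $e_j=(1,\omega_j)$ are $Q$-orthogonal.

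Write $X\in\mathbb R^{1+n}$ as $X=c_1e_1+c_2e_2+X'$, with $X'$ $Q$-orthogonal to $e_1$ and $e_2$. Set
$$Q_1(X)=c_2^2Q(e_2)+\tfrac12Q(X'),\qquad Q_2(X)=c_1^2Q(e_1)+\tfrac12Q(X').$$
Then $Q=Q_1+Q_2$, and $Q_j$ is nonnegative with kernel $\mathbb Re_j$. Therefore $Q_j(t,y)=B_j(y-t\omega_j)$ with $B_j$ positive definite. ∎

### 4.3. Back-propagating the beams

Let $\Phi_j$ be the beam with parameters $(x,\omega_j,\kappa,B_j)$. We follow $\Phi_1$ backwards until the time $a$ at which its center is in $\mathcal O$, and define a source $f_\sigma$.

- For interior measurements, $f_\sigma=[\partial_t^2,\chi]\Phi_1$, where $\chi(t)$ rises from $0$ to $1$ just before time $a$.
- For boundary measurements, we discard the pieces of $\Phi_1$ that precede the reflection at time $a$. Then $f_\sigma$ is the trace of the outgoing piece near $(a,\gamma_v(a))$.

In the same way, $\overline{\Phi_2}$ defines $f'_\sigma$ near time $b$. The data are invariant under time translation and $b-a<T$. We may therefore keep the crossing at $t=0$, and use on each $\Sigma_i$ a measurement interval of length $T$ that contains the supports of both sources. Time integrals are taken over this interval.

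Let $u_\sigma=u_{q_*}^{f_\sigma}$ and $w_\sigma=w_{q_*}^{f'_\sigma}$. By (G1) and energy estimates, up to negligible errors, $u_\sigma$ is $\Phi_1$ switched on at time $a$, and $w_\sigma$ is $\overline{\Phi_2}$ switched off at time $b$. Moreover,
$$\|f_\sigma\|_{H^m}+\|f_\sigma'\|_{H^m}\lesssim\lambda^{m+1}. \tag{4.2}$$

With $c_\lambda=(2\pi)^{-1/2}\lambda^{1/2-n/4}$, we define the *beam data*
$$F(p)(\sigma)=c_\lambda\,(\Lambda_{q_*+p}-\Lambda_{q_*})(f_\sigma,f'_\sigma).$$
By (3.1) and (3.3), $F=L+N$, where
$$Lp(\sigma)=c_\lambda\int\langle p\,u_\sigma,w_\sigma\rangle\,dt,\qquad N(p)(\sigma)=-c_\lambda\int\langle pE_p(p\,u_\sigma),w_\sigma\rangle\,dt .$$

### 4.4. Analysis of the linear term

**Proposition 4.2.** *Let $r\ge1/2$. Then $L:H^r_K\to\mathcal Y^r$ is bounded. If $p\in H^{r-1/2}_K$ and $Lp\in\mathcal Y^r$, then $p\in H^r_K$ and*
$$\|p\|_{H^r}\lesssim\|Lp\|_{\mathcal Y^r}+\|p\|_{H^{r-1/2}} .$$

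*Proof.* **Step 1** (The product of the beams). Fix a small $t_0>0$. By simple visibility and compactness, $u_\sigma w_\sigma$ is negligible on $K$ for $|t|\ge t_0/2$.

For $|t|\le t_0$, the centers separate linearly in $t$, so $\operatorname{Im}(\theta_1+\theta_2)\gtrsim t^2+|y|^2$. Put $(t',y')=\lambda^{1/2}(t,y)$. After a cut-off to $|t|\le t_0$, property (G3), formula (4.1) and Lemma 4.1 give
$$\Phi_1\overline{\Phi_2}=\lambda^{n/2}e^{i\xi\cdot y}\Big(e^{-Q(t',y')/2}+\lambda^{-1/2}\rho_\sigma(t',y')\Big),$$
with $\rho_\sigma$ bounded in the Schwartz space of $\mathbb R^{1+n}$. Since $\int e^{-Q(t',y')/2}dt'=\sqrt{2\pi}\,e^{-|y'|^2/2}$, we obtain
$$Lp(\sigma)=\langle p,\psi_{(x,\xi)}\rangle+\lambda^{-1/2}\langle p,m_\sigma\rangle+O(\lambda^{-\infty})\|p\|_{L^2}, \tag{4.3}$$
where the $m_\sigma$ are molecules with centers $(x,\xi)$.

**Step 2** (Summation). The map $\sigma\mapsto(x,\xi)$ is well-spread, because cells have bounded volume. By Lemma 2.2, the first term in (4.3) is bounded in $\mathcal Y^r$ by $C\|p\|_{H^r}$, and the other two by $C\|p\|_{H^{r-1/2}}$. The sets $V_i(x)$ have measure bounded below, so Lemma 2.3 gives the second assertion. ∎

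## 5. Multiple scattering

The next result shows that the nonlinear terms gain a fixed fraction of a derivative. It uses the fact that $\Sigma$ contains an open set of directions $v$ for each covector.

**Proposition 5.1.** *Let $s>n/2$. Then $N:H^s_K\to\mathcal Y^{s+1/16}$ is holomorphic, and bounded on bounded sets.*

*Proof.* For each $\sigma$, the function $p\mapsto N(p)(\sigma)$ is holomorphic. It is therefore enough to prove the bound. Let $p$ range over a bounded subset of $H^s_K$, and consider the part $\Sigma^j$ of $\Sigma$ where $2^j\le\lambda<2^{j+1}$.

**Step 1** (Splitting the potential). Let $\epsilon=1/(8s)$. We mollify $p$ in charts at the scale $2^{-j(1-\epsilon)}$, using a compactly supported kernel with sufficiently many vanishing moments. This gives $p=V+p'$, with
$$\|V\|_{H^s}\lesssim1,\qquad\|\partial^\alpha V\|_\infty\lesssim2^{j(1-\epsilon)|\alpha|},\qquad\|p'\|_{L^2}\lesssim2^{-js+j/8}. \tag{5.1}$$
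We fix $\vartheta\in C_c^\infty(M^\circ)$ equal to one on the supports of all these functions. The formula for $N$ also defines $N(V)$.

**Step 2** (The slowly varying part). We show that $N(V)(\sigma)=O(2^{-jJ})$ on $\Sigma^j$ for every $J$, uniformly in $p$ and $\sigma$. It suffices to consider sequences with $j\to\infty$ along which $(x,2^{-j}\xi,v)$ converges. We use the semiclassical wavefront set, with parameter $2^{-j}$, in $\mathbb R\times M^\circ$.

The wavefront sets of $u_\sigma$ and $\overline{w_\sigma}$ lie in reflected bicharacteristics $\beta_1$ and $\beta_2$. These are disjoint, since they are distinct at $t=0$. By (5.1) and non-stationary phase, multiplication by $V$ does not enlarge wavefront sets. The operator $E_0$ propagates them forwards along reflected bicharacteristics [23]. Hence the wavefront set of
$$U_i=V(E_0V)^iu_\sigma$$
lies in $\beta_1$ for every $i$. Consequently, $\int\langle U_i,w_\sigma\rangle\,dt$ is negligible.

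Also, $U_i$ is localized at spatial frequencies comparable to $2^j$. By (3.2) with $r=0$, and induction, $\|U_i\|_{L^2}\lesssim2^{-ji}$. The claim now follows from the finite Born series
$$VE_V(Vu_\sigma)=\sum_{i=1}^J(-1)^{i-1}U_i+(-1)^JVE_VU_J ,$$
since $J$ is arbitrary.

**Step 3** (A Hilbert–Schmidt bound). Choose a semiclassical cut-off $\Theta$ to frequencies comparable to $2^j$, with kernel supported in the interior. We require that it fix $\vartheta u_\sigma(t)$ and $\vartheta w_\sigma(t)$, for $\sigma\in\Sigma^j$, up to negligible errors. Its norm from $L^2$ to $\mathcal H^r$ is $O(2^{jr})$ for every $r$.

By (3.2), the operator $Y=W_p(t)\,p\,\Theta$ has norm $O(2^{-j})$ on $L^2$, and norm $O(2^{j(s-1)})$ from $L^2$ to $H^s$. The Gagliardo–Nirenberg inequality gives
$$\|Y\|_{L^2\to L^\infty}\lesssim2^{j(n/2-1)}.$$
The rows of the kernel of $Y$ thus have $L^2$ norm $O(2^{j(n/2-1)})$. Therefore
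$$\|p'W_p(t)\,p\,\Theta\|_{HS}\lesssim2^{j(n/2-1)}\|p'\|_{L^2}. \tag{5.2}$$
The same bound holds for $p'W_V(t)V\Theta$.

By Duhamel's formula,
$$pW_p(t)p-VW_V(t)V=p'W_p(t)p-\int_0^tVW_V(t-t')\,p'W_p(t')p\,dt'+VW_V(t)p' .$$
We apply (5.2) to the first two terms and to the transpose of the third. It follows that
$$\mathcal K_t=\Theta^{\top}\big(pW_p(t)p-VW_V(t)V\big)\Theta$$
has a kernel satisfying
$$\|\mathcal K_t\|_{L^2(M\times M)}\lesssim2^{j(n/2-1)}\|p'\|_{L^2}. \tag{5.3}$$

**Step 4** (Summation over pairs of beams). Up to a negligible error,
$$N(p)(\sigma)-N(V)(\sigma)=-c_\lambda\iint_{t'<t}\big\langle\mathcal K_{t-t'},\ \vartheta w_\sigma(t)\otimes\vartheta u_\sigma(t')\big\rangle\,dt'\,dt .$$
For fixed $t$ and $t'$, the tensor products are molecules on $M\times M$, by (G2).

We claim that they are well-spread for the measure $2^{j(n-1)/2}d\sigma$. The initial centers $(x,\lambda\kappa\omega_1)$ and $(x,\lambda\kappa\omega_2)$ determine $(x,\xi,v)$ in a Lipschitz way, once the frequencies are divided by $2^j$. The flow between interior points is locally bi-Lipschitz, since all reflections are transversal. Hence a cell confines $\sigma$ to boundedly many sets of size $2^{-j/2}$ in $x$, size $2^{j/2}$ in $\xi$, and size $2^{-j/2}$ in $v$. Such a set has measure $O(2^{-j(n-1)/2})$, which proves the claim.

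Lemma 2.2 with $r=0$, Minkowski's inequality, (5.3) and (5.1) now give
$$\int_{\Sigma^j}|N(p)|^2d\sigma\lesssim2^{j(1-n/2)}\,2^{-j(n-1)/2}\,2^{j(n-2)}\,2^{-2js+j/4}=2^{-2js-j/4}.$$
We multiply by $2^{2j(s+1/16)}$ and sum over $j$. ∎

## 6. Stability estimates

**Theorem 6.1.** *Assume that $T>2\operatorname{diam}M$ and that every covector over $K$ is simply visible. Let $m\ge0$ be an integer, $k>s>n/2$ and $E>0$. Let $\mathcal B$ be the set of real potentials $q\in q_*+H^k_K$ with $\|q\|_{H^k}\le E$.*

*(a) For every $q_0\in\mathcal Q$ there are $C,\mu>0$ such that*
$$\|q-q_0\|_{H^s}\le C\|\Lambda_q-\Lambda_{q_0}\|_m^{\mu},\qquad q\in\mathcal B. \tag{6.1}$$

*(b) There is an open dense set $\mathcal Q_0\subset\mathcal Q$, independent of $m,s,k$ and $E$, with the following property. Every $q_0\in\mathcal Q_0$ has an $H^s$-neighborhood $\mathcal N$ such that*
$$\|q_1-q_2\|_{H^s}\le C\|\Lambda_{q_1}-\Lambda_{q_2}\|_m^{\theta},\qquad\theta=\frac{k-s}{k+2m+n+2},$$
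*for all $q_1,q_2\in\mathcal B\cap\mathcal N$.*

### 6.1. Preliminary steps

From now on, $H^s_K$ consists of real functions. The beam data may omit part of the measurements, so we complete them. Let $e_1,e_2,\dots\in C_c^\infty((0,T)\times\mathcal O)$ have unit $H^m$ norm and dense span in $L^2$. Set
$$D(p)=\big(2^{-i-j}(\Lambda_{q_*+p}-\Lambda_{q_*})(e_i,e_j)\big)_{i,j\ge1},\qquad\mathbf F=(F,D).$$
By Propositions 4.2 and 5.1, $\mathbf F:H^s_K\to\mathcal Y^s\oplus\ell^2$ is real-analytic for every $s>n/2$.

**Lemma 6.2.** *Let $s>n/2$.*

*(i) For every $p\in H^s_K$, the derivative $\mathbf F'(p)$ has closed range and finite-dimensional kernel.*

*(ii) If $p_0$ is smooth and $\mathbf F(p)=\mathbf F(p_0)$, then $p=p_0$.*

*(iii) If $p_0$ is smooth, then the kernel of $\mathbf F'(p_0)$ consists of smooth functions.*

*Proof.* Choose $s'\in(n/2,s)$ with $s'\ge s-1/16$. By Proposition 5.1, $N'(p)$ is bounded from $H^{s'}_K$ to $\mathcal Y^s$. Proposition 4.2 then gives
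$$\|h\|_{H^s}\lesssim\|F'(p)h\|_{\mathcal Y^s}+\|h\|_{H^{s'}} .$$
The embedding $H^s_K\subset H^{s'}_K$ is compact, and (i) follows.

For (ii), note that $F(p_0)\in\mathcal Y^r$ for every $r$. Thus $Lp=F(p_0)-N(p)\in\mathcal Y^{s+1/16}$, and Proposition 4.2 gives $p\in H^{s+1/16}_K$. By iteration, $p$ is smooth. Since $D(p)=D(p_0)$, the data coincide, and Theorem 3.1 gives $p=p_0$.

For (iii), apply the same iteration to the equation $Lh=-N'(p_0)h$. ∎

We use the Łojasiewicz inequality [31] in the following form. If a nonnegative real-analytic function $G$ on a neighborhood of $0\in\mathbb R^d$ vanishes only at $0$, then $G(\alpha)\ge c|\alpha|^\nu$ near $0$, for some $c,\nu>0$.

**Lemma 6.3.** *Let $\mathbf F$ be a real-analytic map between Hilbert spaces. Assume that $\mathbf F'(p_0)$ has closed range and a kernel of finite dimension $d$, and that $\mathbf F(p)=\mathbf F(p_0)$ only for $p=p_0$.*

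*(i) For some $\nu\ge1$, we have $\|p-p_0\|^\nu\lesssim\|\mathbf F(p)-\mathbf F(p_0)\|$ near $p_0$.*

*(ii) If $\dim\ker\mathbf F'(p)$ is constant near $p_0$, then $d=0$.*

*Proof.* Let $\alpha$ be the projection of $p-p_0$ onto the kernel of $\mathbf F'(p_0)$. Let $\beta$ be the projection of $\mathbf F(p)-\mathbf F(p_0)$ onto its range. By the inverse function theorem, $(\alpha,\beta)$ are analytic coordinates near $p_0$. In these coordinates,
$$\mathbf F(p)-\mathbf F(p_0)=(\beta,\mathbf G(\alpha,\beta)).$$

The analytic function $\|\mathbf G(\alpha,0)\|^2$ vanishes only at $\alpha=0$. Hence, for some $\nu\ge1$,
$$|\alpha|^\nu\lesssim\|\mathbf G(\alpha,0)\|\lesssim\|\mathbf G(\alpha,\beta)\|+\|\beta\| ,$$
which gives (i).

The kernel of $\mathbf F'(p)$ is isomorphic to that of $\partial_\alpha\mathbf G$. Under the hypothesis of (ii), $\partial_\alpha\mathbf G$ therefore vanishes identically. Then $\mathbf G(\alpha,0)=0$ for all small $\alpha$, and so $d=0$. ∎

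### 6.2. Proof of the main result

*Proof of Theorem 6.1.* We enlarge $E$, if necessary, so that $q_0\in\mathcal B$.

**Step 1** (The beam data are controlled by the measurements). Let $q_i=q_*+p_i\in\mathcal B$ and $\delta=\|\Lambda_{q_1}-\Lambda_{q_2}\|_m$. By (4.2),
$$|F(p_1)(\sigma)-F(p_2)(\sigma)|\lesssim\lambda^{2m+2}\delta .$$
The difference is thus $O(\delta)$ in $\mathcal Y^{-(2m+n+2)}$. It is bounded in $\mathcal Y^k$, by Propositions 4.2 and 5.1. Moreover, $\|D(p_1)-D(p_2)\|\le\delta$, and $\delta$ is bounded on $\mathcal B$. Hölder's inequality gives
$$\|\mathbf F(p_1)-\mathbf F(p_2)\|_{\mathcal Y^s\oplus\ell^2}\lesssim\delta^\theta. \tag{6.2}$$

**Step 2** (Proof of (a)). By Lemma 6.2, we can apply Lemma 6.3(i) at $p_0=q_0-q_*$. Together with (6.2), this gives (6.1) near $q_0$, with $\mu=\theta/\nu$. The set $\mathcal B$ is compact in $H^s$, and $\mathbf F(p)\ne\mathbf F(p_0)$ for $p\neq p_0$. Hence $\|\mathbf F(p)-\mathbf F(p_0)\|$ is bounded below on the rest of $\mathcal B$, and (6.1) holds there too.

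**Step 3** (Proof of (b)). Let $\mathcal Q_0$ consist of the $q_*+p_0\in\mathcal Q$ for which $\mathbf F'(p_0)$ is injective. The kernel is that of the linearized measurements, and it consists of smooth functions by Lemma 6.2(iii). Thus $\mathcal Q_0$ does not depend on $m$ or $s$.

At such a point, $\mathbf F'(p_0)$ is bounded below. It follows that $\mathcal Q_0$ is open, and that
$$\|p_1-p_2\|_{H^s}\lesssim\|\mathbf F(p_1)-\mathbf F(p_2)\|$$
near $p_0$. With (6.2), this is the required estimate.

It remains to prove density. A nonempty open subset of $\mathcal Q$ contains all the smooth elements of some ball in $q_*+H^r_K$, with $r$ large. The function $\dim\ker\mathbf F'(p)$ is upper semicontinuous on this ball, so it is constant near a point where it is minimal. Choose a smooth $p_0$ in that neighborhood. By Lemmas 6.2 and 6.3(ii), $q_*+p_0\in\mathcal Q_0$. ∎

## 7. Invisible covectors

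We now drop the visibility assumption.

**Theorem 7.1.** *Assume that there is an invisible covector $(x_0,\xi_0)$, with $x_0$ in the interior of $K$. For every $q_0\in\mathcal Q$ and every $k$, there are $q_\lambda\in\mathcal Q\setminus\{q_0\}$ that converge to $q_0$ in $H^k$ and satisfy*
$$\|\Lambda_{q_\lambda}-\Lambda_{q_0}\|_0\lesssim\|q_\lambda-q_0\|_{L^2}^2 .$$
*In particular, (6.1) fails for every $\mu>1/2$ when $E>\|q_0\|_{H^k}$.*

*Proof.* Choose coordinates near $x_0$, and a linear function $\phi$ with $d\phi=\xi_0$ at $x_0$. Let $\alpha\neq0$ be a real smooth function supported in a sufficiently small neighborhood of $x_0$. Write $u=u^f_{q_0}$, $w=w^{f'}_{q_0}$ and $P=P_{q_0}$, where $\|f\|_{L^2},\|f'\|_{L^2}\le1$. We show that, uniformly in $f$ and $f'$,
$$\int\langle\alpha e^{i\lambda\phi}u,w\rangle\,dt=O(\lambda^{-\infty}),\qquad\lambda\to+\infty. \tag{7.1}$$

**Step 1** (A partition of phase space). Invisibility implies $x_0\notin\overline{\mathcal O}$, so $Pu=Pw=0$ near $\mathbb R\times\{x_0\}$. Let $\Gamma_-$ and $\Gamma_+$ be the closed sets of null covectors $(t,x;\tau,\eta)$ whose rays meet $[0,T]\times\overline{\mathcal O}$ in the past and in the future, respectively. The ray in question has velocity $-\eta/\tau$.

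By propagation of singularities, $WF(u)\subset\Gamma_-$ and $WF(w)\subset\Gamma_+$. By the closed graph theorem, the corresponding microlocal Sobolev estimates are uniform in $f$ and $f'$.

Put $r=2\eta\cdot d\phi+\lambda|d\phi|^2$. At $x=x_0$, every $(t,\tau,\eta,\lambda)$ with $\lambda\ge0$ and $(\tau,\eta,\lambda)\ne0$ satisfies one of the following conditions.

- (0) $r\ne0$.
- (1) The covector $(\tau,\eta)$ is nonzero and does not belong to $\Gamma_-$.
- (2) The covector $(\tau,\eta+\lambda\xi_0)$ is nonzero and does not belong to $\Gamma_+$.

Indeed, if $r=0$, then $(\tau,\eta)\neq0$ and $\eta+\lambda\xi_0=R_{\xi_0}\eta$. If (1) and (2) both failed, the direction $v=-\eta/\tau$ would contradict invisibility.

The three conditions are open and homogeneous. Take a subordinate partition of unity $b_0+b_1+b_2$, homogeneous of degree zero in $(\tau,\eta,\lambda)$, whose sum is a cut-off in $t$ equal to one on $[0,T]$. If $\operatorname{supp}\alpha$ is small, condition $(i)$ holds on the support of $b_i$ for all $x$ near $\operatorname{supp}\alpha$. We insert the operators $\operatorname{Op}(b_i)$ in front of $u$ in (7.1), after cutting off $u$ to the chart.

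**Step 2** (The regular parts). On the support of $b_1$ we have $|(\tau,\eta)|\gtrsim\lambda$, and $u$ is microlocally smooth. Hence $\|\alpha\operatorname{Op}(b_1)u\|_{L^2}=O(\lambda^{-\infty})$.

For $b_2$, write $e^{i\lambda\phi}\operatorname{Op}(b_2)=\operatorname{Op}(\tilde b_2)e^{i\lambda\phi}$, where $\tilde b_2$ is $b_2$ translated by $\lambda\xi_0$ in $\eta$. After transposition, the same argument applies to $w$, since $\Gamma_+$ is symmetric.

**Step 3** (The non-resonant part). Let $\mathcal S^j$ be the class of symbols of order $j$ for the weight $\lambda+|(\tau,\eta)|$ that are supported in $\operatorname{supp}(\alpha b_0)$. On this support, $|r|$ is comparable to the weight. The conjugated operator is
$$P_\lambda=e^{-i\lambda\phi}Pe^{i\lambda\phi}=P+\lambda\big(\operatorname{Op}(r)-i\Delta_g\phi\big).$$

Given $b\in\mathcal S^0$, let $C=\operatorname{Op}(b/(\lambda r))$. Its symbol is in $\lambda^{-1}\mathcal S^{-1}$. The commutator $[P,C]$ has symbol in $\lambda^{-1}\mathcal S^0$. Therefore, up to negligible operators,
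$$P_\lambda C-CP=\operatorname{Op}(b)+\lambda^{-1}\operatorname{Op}(b'),\qquad b'\in\mathcal S^0 .$$
On the other hand,
$$\int\langle e^{i\lambda\phi}(P_\lambda C-CP)u,w\rangle\,dt=\int\langle e^{i\lambda\phi}Cu,Pw\rangle\,dt-\int\langle e^{i\lambda\phi}CPu,w\rangle\,dt .$$
This is negligible, because $Pu=Pw=0$ near the support of the symbol. The contribution of $b$ thus equals that of $-\lambda^{-1}b'$, up to a negligible error. We start with $b=\alpha b_0$ and iterate. This proves (7.1).

**Step 4** (The nonlinear estimate). Conjugating $f$ and $f'$ gives (7.1) with $-\phi$ in place of $\phi$. Let $q_\lambda=q_0+\lambda^{-J}\alpha\cos(\lambda\phi)$, with $J>k$. Then $q_\lambda\to q_0$ in $H^k$, and $\|q_\lambda-q_0\|_{L^2}\asymp\lambda^{-J}$.

We expand the data by (3.1) and (3.3), with $q_0$ as the reference potential. The linear term is negligible, by (7.1). The remainder is $O(\|q_\lambda-q_0\|_\infty^2)=O(\lambda^{-2J})$. ∎

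**Remark 7.2.** Estimate (7.1) also shows that the linearized problem has no stability estimate between any pair of Sobolev norms.

As an example, let $M$ be a Euclidean ball, let $K$ be a neighborhood of its center, and let $\mathcal O$ be a boundary cap of angular radius less than $\pi/4$. Rays through the center are diameters. A covector at the center that makes an angle $\pi/4$ with the axis of the cap is invisible for every $T$.

## 8. Proofs related to the visibility conditions

### 8.1. Generic metrics

Let $\mathcal G$ be the space of smooth metrics on $M$ for which $\partial M$ is empty or strictly convex. We may also restrict $\mathcal G$ to a fixed conformal class, since all perturbations below are conformal.

**Theorem 8.1.** *There is a residual set $\mathcal G_0\subset\mathcal G$ such that, for $g\in\mathcal G_0$ and all $\mathcal O$, $K$ and $T$, every visible covector is simply visible.*

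*Proof.* Fix $g$ and $(x,\xi)$, and write $R=R_\xi$. We say that a direction $v\in S_xM$, with $v\cdot\xi\ne0$, has an *event* at a time $t\ne0$ in each of these cases:

- (N) one of the rays $\gamma_v$, $\gamma_{Rv}$ hits $\partial M$ normally;
- (L) one of these rays returns to $x$;
- (C) $\gamma_v(t)=\gamma_{Rv}(t)\in M^\circ$.

The directions that satisfy (3.4) form an open set. If one of them has $v\cdot\xi\neq0$ and no event, then $(x,\xi)$ is simply visible. It therefore suffices to show that, for generic $g$ and all $(x,\xi)$, the directions with events form a meagre set.

**Step 1** (Selection of four events). The directions with events form a countable union of closed sets. Suppose that it is not meagre. Then it contains an open set, and after changing $v$ to $-v$ we may assume that all the event times are positive.

For each direction in this open set we select one event. We take an event (C) if there is one that precedes all events (N) and (L). Otherwise we take the earliest event (N) or (L). The one or two arcs involved do not return to $x$ before the selected time. A selected loop with initial velocity $v$ cannot return with velocity $-v$, for it would then reflect normally at its midpoint.

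Choose four directions $v_1,\dots,v_4$ in the open set, each proportional to a rational vector in a chart from a fixed countable atlas. We require that the eight vectors $v_i,Rv_i$ be distinct, and that none be the reversed final velocity of a loop selected for another index. At each stage this excludes only finitely many directions, because a first-return loop is determined by its final velocity.

Near $x$, the selected arcs now consist of segments with pairwise distinct directions. Each event therefore has an arc with a short piece, close to $x$ but not containing it, that is traversed exactly once by all the selected arcs together.

**Step 2** (Independence of the events). An event (L) or (C) imposes $n$ equations and introduces one unknown time. An event (N) imposes $n-1$ equations, namely that the tangential velocity vanish at a given reflection. The remaining unknowns $(x,\xi/|\xi|)$ have dimension $2n-1$. The number of equations thus exceeds the number of unknowns by
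$$4(n-1)-(2n-1)>0 .$$

Consider perturbations $e^{2f}g$, with $f$ supported near one of the pieces found in Step 1. The values of $f$ along the piece change the travel time. Its normal gradient acts as an arbitrary compactly supported force in the Jacobi equation. Together, they produce every infinitesimal variation of the position and direction at the end of the piece.

The subsequent flow has invertible differential, and the other arcs are unaffected. Hence there is a finite-dimensional space $\mathcal A$ of functions $f$ such that the equations of the four events have surjective differential in $f\in\mathcal A$.

**Step 3** (Dimension count). Surjectivity persists for metrics in a neighborhood $\mathcal U$ of $g$, and for unknowns in a compact neighborhood $\mathcal V$ of the given ones. Let $Z$ be the set of metrics in $\mathcal U$ for which the equations have a solution in $\mathcal V$. It is closed in $\mathcal U$.

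For each $g'\in\mathcal U$, the small $f\in\mathcal A$ with $e^{2f}g'\in Z$ lie in the projection of a manifold of dimension less than $\dim\mathcal A$. They form a null set, so $Z$ is nowhere dense.

There are countably many choices of charts, rational vectors, types of events and numbers of reflections. For each choice, the configurations form a second countable space, which is covered by countably many sets $\mathcal U\times\mathcal V$. We let $\mathcal G_0$ be the complement of the union of the corresponding sets $Z$. ∎

**Corollary 8.2.** *Let $g\in\mathcal G_0$ and $T>2\operatorname{diam}M$.*

*(a) If every covector over $K$ is visible, then the conclusions of Theorem 6.1 hold.*

*(b) Suppose that (6.1) holds with some $\mu>1/2$, for one choice of $q_0,m,s,k$ and $E>\|q_0\|_{H^k}$. Then every covector over $K$ is visible from each open set $\mathcal O'\supset\overline{\mathcal O}$, in each time $T'>T$.*

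*Proof.* Part (a) follows from Theorems 8.1 and 6.1. In (b), Theorem 7.1 excludes invisible covectors over the interior of $K$. The set of invisible covectors is open, so there are none over $K$. ∎

### 8.2. Examples

For $x\in M^\circ$, let $\mathcal E_x\subset S_xM$ be the open set of directions whose rays meet $\mathcal O$ at some positive time.

**Corollary 8.3.** *The conclusions of Theorem 6.1 hold for all sufficiently large $T$ in each of the following cases.*

*(a) The metric is in $\mathcal G_0$ and, for every $x\in K$, the set $\mathcal E_x$ is dense or has more than half of the measure of $S_xM$.*

*(b) The manifold is closed, the metric is in $\mathcal G_0$ and has negative curvature, $K=M$, and $\mathcal O$ is any nonempty open set.*

*(c) The manifold is any flat torus $\mathbb R^n/\mathcal L$, $K=M$, and $\mathcal O$ is any nonempty open set.*

*Proof.* By openness and compactness, it suffices to show that each covector is simply visible in some time.

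(a) The sets $-\mathcal E_x$ and $R_\xi\mathcal E_x$ intersect. Any common element satisfies (3.4) for some $T$, and Theorem 8.1 applies.

(b) On the universal cover, the exponential map does not decrease distances. The image of any open cone of directions thus contains arbitrarily large balls, and meets a lift of $\mathcal O$. Hence $\mathcal E_x$ is dense, and (a) applies.

(c) Let $|\xi|=1$ and $v=\sqrt{1-\epsilon^2}\,e+\epsilon\xi$, where $e\perp\xi$ is a unit vector and $0<|\epsilon|<1$. The rays $\gamma_v$ and $\gamma_{R_\xi v}$ meet at time $t$ exactly when $2t\epsilon\xi\in\mathcal L$.

Suppose first that no nonzero lattice vector is parallel to $\xi$. Then the rays meet only at $t=0$. For almost every $v$, both are dense in both time directions, and we are done.

Otherwise, let $l$ be the length of a shortest nonzero lattice vector parallel to $\xi$. The rays do not meet for $0<|t\epsilon|<l/2$. Let $Z$ be the closure of the image of $\xi^\perp$ in the torus, and choose $e$ so that the line $\mathbb Re$ is dense in $Z$. Since $\mathcal O$ is open, it contains a ball of radius $2\rho$ centered at a point $x+\zeta+r\xi$, with $\zeta\in Z$ and $\rho<|r|<l/2-\rho$.

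Take $\epsilon$ small, with $\epsilon r<0$. We have
$$\gamma_v(-t)=x-t\sqrt{1-\epsilon^2}\,e-t\epsilon\xi,\qquad\gamma_{R_\xi v}(t)=x+t\sqrt{1-\epsilon^2}\,e-t\epsilon\xi .$$
The inequality $|t\epsilon+r|<\rho$ holds on an interval of positive times of length $2\rho/|\epsilon|$. For small $\epsilon$, each of the curves $\pm t\sqrt{1-\epsilon^2}\,e$ passes within distance $\rho$ of $\zeta$ during this interval. Both rays therefore reach $\mathcal O$ at times with $|t\epsilon|<l/2$, and $(x,\xi)$ is simply visible. ∎

## Appendix A. Wave molecules

*Proof of Lemma 2.2.* We follow [8, Appendix B]. Let $A$ be a properly supported pseudodifferential operator of order $r$. In the rescaled variable $y'=\lambda^{1/2}y$, it acts on the profile $a_\sigma$ through the symbol $A(\lambda^{-1/2}y',\xi_\sigma+\lambda^{1/2}\eta')$. After division by $\lambda^r$, all derivatives of this symbol are bounded by powers of $1+|\eta'|$, uniformly in $\sigma$. Hence the functions $\lambda^{-r}Am_\sigma$ are molecules with the same centers. Using an elliptic $A$ and a parametrix, we reduce to $r=0$.

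Suppose that $\lambda\le\lambda'\le2\lambda$. Integration by parts gives, for every $J$,
$$|\langle m_\sigma,\overline{m_{\sigma'}}\rangle|\lesssim\big(1+\lambda^{1/2}d(x_\sigma,x_{\sigma'})+\lambda^{-1/2}|\xi_\sigma-\xi_{\sigma'}|\big)^{-J}$$
when the base points are close. If they are far apart, or if $\lambda'\ge2\lambda$, the inner product is $O(\lambda'^{-J})$.

We sum over cells. Since the family is well-spread, the integral of this kernel in either variable is bounded. Schur's test gives the second inequality of the lemma, and the first follows by duality. ∎

*Proof of Lemma 2.3.* Let $\varpi(x,\xi)$ be a smooth cut-off, supported in $\{x\in K',\ |\xi|\ge\lambda_0\}$ and equal to one for $x$ near $K$ and large $|\xi|$. Consider
$$Sp=\int\varpi(z)\,\langle p,\psi_z\rangle\,\overline{\psi_z}\,dz .$$
Its kernel at $(y,y')$ has the phase $\xi\cdot(\exp_x^{-1}y'-\exp_x^{-1}y)$. In a chart, a linear change of the variable $\xi$ turns this phase into $\xi'\cdot(y'-y)$.

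We then integrate in $x$ against the factor
$$|\xi|^{n/2}e^{-|\xi|(d(x,y)^2+d(x,y')^2)/2}.$$
A derivative in $y$ or $y'$ costs $|\xi|^{1/2}$, and a derivative in $\xi'$ gains $|\xi|^{-1}$. The resulting amplitude is therefore in $S^0_{1,1/2}$. On the diagonal near $K$, it is a positive constant modulo $S^{-1/2}_{1,1/2}$.

Thus $Sp=c_np+\mathcal Rp$ for $p$ supported in $K$, where $c_n>0$ and $\mathcal R$ has order $-1/2$. The second bound of Lemma 2.2, applied to $Sp$, completes the proof. ∎
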